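\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\tom}{\widetilde\omega}
\DeclareMathOperator{\Lock}{Lock}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Typical periodic optimization for smooth observables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every uniformly expanding map of a compact manifold, and for every $C^2$ Axiom A diffeomorphism of a surface, the observables with a unique and periodic minimizing measure contain an open, dense and prevalent subset of $C^r$, for each $1\le r\le\infty$. This settles the conjecture of Yuan and Hunt for these systems. For an arbitrary Lipschitz system in a manifold with the Anosov shadowing property, and thus for Axiom A diffeomorphisms in every dimension, we prove the same statement in $C^2$. The results allow a weight, and no Ma\~n\'e lemma is assumed.
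\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Context and motivation:}
Ergodic optimization asks which invariant measures minimize the integral of a given observable. For a chaotic system and a typical observable, the expected answer is a single periodic orbit. Hunt and Ott \cite{HO} conjectured this with ``typical'' understood in the sense of measure. Yuan and Hunt \cite[Conjecture 1.1]{YH} conjectured it for topologically generic smooth observables over Axiom A and uniformly expanding systems.

In low regularity the topological conjecture is a theorem. Contreras \cite{Co} proved it for Lipschitz observables over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} proved it for H\"older, Lipschitz and $C^1$ observables over systems with the Anosov shadowing property and the Ma\~n\'e--Conze--Guivarc'h--Bousch property. These proofs add a multiple of the distance to a periodic orbit, which is not a small perturbation in $C^2$, and \cite[Section 4]{HLMXZ} leaves higher regularity open. Gao, Shen and Zhang \cite{GSZ} then obtained both the topological and the measure-theoretical statement, in every regularity, for real analytic expanding maps of the circle. They deduced the $C^r$ case for a residual set of $C^r$ expanding circle maps. As far as we know, for $r\ge2$ the conjecture has remained open for general expanding circle maps, for expanding maps in higher dimension, and for Anosov diffeomorphisms. In symbolic dynamics, after work of Bochi and Zhang \cite{BZ} and of Ding, Li and Zhang \cite{DLZ}, Hao, Koval and Li \cite{HKL} recently proved that periodic optimization is prevalent among Lipschitz functions on a one-sided subshift of finite type.

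\medskip
\noindent{\bf Summary of the main result:}
The following is a special case of Theorem \ref{T:Main}.

\medskip
\noindent{\bf Theorem A:} {\em The observables whose minimizing measure is unique and periodic contain an open, dense and prevalent subset of $C^r(M)$ in each of these cases:
\begin{itemize}
\item any Axiom A diffeomorphism of a compact manifold $M$, and $r\le2$;
\item any $C^1$ expanding map of a compact manifold $M$, and $1\le r\le\infty$;
\item any $C^2$ Axiom A diffeomorphism of a compact surface $M$, and $1\le r\le\infty$.
\end{itemize}}

\noindent The part of the Yuan--Hunt conjecture that we do not settle concerns $r\ge3$ and non-conformal diffeomorphisms in dimension at least three.

\medskip
\noindent{\bf Remarks on the techniques of the proof:}
We do not construct a periodic orbit. We perturb at random and assume that the support $K$ of the minimizing measure is infinite. Then all accurate periodic pseudo-orbits in $K$ have exactly the same word frequencies, and this forces $K$ to have linear complexity along a sequence of scales. An arithmetic argument nevertheless gives two pseudo-orbits of accuracy $\delta^{11/5}$ that can be told apart at scale $\delta$. This is a contradiction for $C^2$ perturbations. For smoother perturbations we extract from these pseudo-orbits a finite configuration, called a polygon, which is detected by a first derivative.

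Several ingredients come from earlier work. The random series follows \cite{BZ,DLZ}. Zero entropy is derived from the closing lemma of Bressaud and Quas \cite{BQ}, as in Morris \cite{Mo}. Prevalence of zero entropy, a countable reduction to sets of small entropy, and the principle that competing orbits share word frequencies all appear in the symbolic setting in \cite{HKL}. Transversality estimates over sets of small entropy are used in \cite{GSZ}. Polygons are metric relatives of the strong bispecial words of \cite{Ca}.

\medskip
\noindent{\bf Organization of the paper:}
Section \ref{S:Set} contains the setting and the main theorem, Section \ref{S:Proof} the proof, and Section \ref{S:Disc} the remaining question. Appendix \ref{S:App} proves the estimate that replaces the Ma\~n\'e lemma.

\section{Settings and results}\label{S:Set}

Let $M$ be a compact smooth manifold, embedded in $\R^D$ and given the Euclidean distance $d$. Let $X\subset M$ be compact and $T:X\to X$ Lipschitz. We write $\nu(g)=\int g\,d\nu$. A \emph{$\delta$-cycle} of length $n$ is a sequence $\gamma=(x_i)_{i\in\Z/n}$ with $d(Tx_i,x_{i+1})\le\delta$ for all $i$. Its empirical measure is $\mu_\gamma=\frac1n\sum_i\delta_{x_i}$. For a periodic orbit $O$ this is the invariant measure $\mu_O$.

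We always assume the \emph{Anosov shadowing property} {\bf (ASP)} of \cite{HLMXZ}: there are $\lambda,\ve_0,C>0$ such that
\begin{enumerate}
\item if $d(T^ix,T^iy)\le\ve_0$ for $0\le i\le n$, then for $0\le k\le n$
\[d(T^kx,T^ky)\le Ce^{-\lambda\min(k,n-k)}\bigl(d(x,y)+d(T^nx,T^ny)\bigr);\]
\item for each $\delta$-cycle $(x_i)_{i\in\Z/n}$ with $\delta\le\ve_0$ there is $y=T^ny$ with $d(T^iy,x_i)\le C\delta$ for all $i$.
\end{enumerate}
This holds for expanding maps and for locally maximal hyperbolic sets \cite{KH}. In particular it holds on the non-wandering set of an Axiom A diffeomorphism, which carries all invariant measures.

We call $T$ \emph{expanding} if the hypothesis of (1) also implies $d(x,y)\le Ce^{-\lambda n}d(T^nx,T^ny)$. We call $T$ \emph{conformal hyperbolic} if it is the restriction of a $C^2$ diffeomorphism $f$ of $M$ to a locally maximal hyperbolic set and, for some Riemannian metric, $Df|E^s$ and $Df|E^u$ are multiples of isometries, except possibly at periodic sinks and sources. The last condition is automatic on surfaces.

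Let $\psi>0$ be a Lipschitz weight on $X$. An invariant probability measure is \emph{$(u,\psi)$-minimizing} if it attains
\[\beta(u;\psi)=\min_\nu\nu(u)/\nu(\psi).\]
When $\psi=1$ we write $\beta(u)$ and say minimizing. Let $\Lock_\psi$ be the set of Lipschitz $u$ for which there is a periodic orbit $O$ such that $\mu_O$ is the only $(u+h,\psi)$-minimizing measure for every $h$ of small Lipschitz norm. This set is open, and invariant under multiplication by positive constants.

A Borel subset $S$ of a complete metric linear space $V$ is \emph{prevalent} \cite{HSY} if some compactly supported probability $P$ on $V$ satisfies $P\{\varphi:u+\varphi\in S\}=1$ for every $u\in V$. Prevalent sets are dense.

\begin{thm}\label{T:Main}
Let $(X,T)$ satisfy {\bf ASP}. The set of $u\in C^r(M)$ with $u|_X\in\Lock_\psi$ is open, dense and prevalent in $C^r(M)$ in each of the following cases:
\begin{itemize}
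\item[I)] $r\in\{1,2\}$;
\item[II)] $T$ is expanding and $r\in\{1,2,\dots,\infty\}$;
\item[III)] $T$ is conformal hyperbolic, $\psi\in C^2(M)$ and $r\in\{1,2,\dots,\infty\}$.
\end{itemize}
\end{thm}

\begin{rem}
Part I) extends Part II) of \cite[Theorem 2.1]{HLMXZ} from $C^1$ to $C^2$, adds prevalence, and removes the Ma\~n\'e--Conze--Guivarc'h--Bousch hypothesis. The measure $P$ in its proof is supported in $C^2(M)$ and works for every Lipschitz $u$. So prevalence also holds in the Lipschitz and $C^{1,\alpha}$ spaces.
\end{rem}

\section{Proof of Theorem \ref{T:Main}}\label{S:Proof}

The proof has four steps.
\begin{itemize}
\item[Step 1.] We reduce the theorem to the statement that, after a random perturbation, a minimizing measure has finite support (Section \ref{S:Random}).
\item[Step 2.] We show that an infinite support would have rigid word frequencies and low complexity (Section \ref{S:Support}).
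\item[Step 3.] We find two accurate cycles that differ at a coarser scale, and prove Part I) (Section \ref{S:PartI}).
\item[Step 4.] We find a polygon, and prove Parts II) and III) (Sections \ref{S:PartII} and \ref{S:PartIII}).
\end{itemize}
We take $\lambda\le1$ and fix a Lipschitz constant $\Lambda\ge e$ for $T$, and also for $T^{-1}$ in Part III). The letters $C,c$ denote positive constants that may change from line to line but do not depend on the scale.

\subsection{A random perturbation}\label{S:Random}

Fix an integer $r\ge2$, with $r=2$ in Part I). Call $u$ \emph{admissible} if it is Lipschitz and, in Part III), of class $C^2$. Let $\pi_0=1$, and let $\pi_1,\dots,\pi_D$ be the coordinate functions. Choose a smooth $\chi\ge0$ supported in $(-1,1)^D$ with $\sum_{z\in\Z^D}\chi(x-z)=1$. The \emph{probes of level} $m\ge1$ are the functions
\[m^{-2}2^{-rm}\chi(2^mx-z)\,\pi_l(x),\qquad 0\le l\le D,\]
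where $z\in\Z^D$ is such that the support of $\chi(2^mx-z)$ meets $M$. List them by increasing level as $\varphi_1,\varphi_2,\dots$. Those of level $m$ have index at most $C2^{Dm}$, and all are uniformly Lipschitz. Let $t=(t_k)$ be independent and uniform on $[0,1]$, and put
\[\Phi_t=\sum_kt_k\varphi_k,\qquad u_t=u+\Phi_t.\]
The supports at each level have bounded overlap, so the series converges in $C^r$ uniformly in $t$. Hence the law of $\Phi_t$ has compact support.

\begin{prop}\label{P:Per}
In each of the three cases, if $u$ is admissible, then $u_t$ has a periodic minimizing measure for almost every $t$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:Main}, assuming Proposition \ref{P:Per}]
\emph{Locking.} This step is known in substance; compare \cite[Proposition 4.1]{HLMXZ}. Let $O$ be a periodic orbit. Let $U$ be a neighbourhood so small that every orbit segment in $U$ follows $O$ within distance $\ve_0$. By {\bf ASP}(1), the sum of $h-\mu_O(h)$ along such a segment is at most $C_O\|h\|_{\rm Lip}$ in absolute value. Cutting generic orbits into these segments and points outside $U$, we get
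\[|\nu(h)-\mu_O(h)|\le C_O\|h\|_{\rm Lip}\,\nu(X\setminus U)\]
for ergodic $\nu$, and hence for all invariant $\nu$. For large $m$, let $\theta$ be the sum of the probes of level $m$ with $l=0$ whose support misses $O$. Then $\theta\ge0$, $\theta=0$ on $O$, and $\theta\ge c$ off $U$. So if $\mu_O$ is minimizing for $g$, then $g+s\theta\in\Lock_1$ for all $s>0$. Each line in the direction $\theta$ therefore contains at most one function that is minimized by $\mu_O$ and is not in $\Lock_1$. There are countably many $O$, so Fubini's theorem and Proposition \ref{P:Per} give $u_t\in\Lock_1$ almost surely.

\emph{The weight.} Apply this to $u-a\psi$, $a\in\R$. For almost every $t$ we have $u_t-a\psi\in\Lock_1$ for almost every $a$. The map $t_0\mapsto a(t_0)=\beta(u_t+t_0;\psi)$ is bi-Lipschitz. Hence, for almost every $t_0\in[0,1]$, the function $g=u_t+t_0-a(t_0)\psi$ is locked on some orbit $O$, and $\mu_O(g)=0$. For small $h$ put $a'=\mu_O(u_t+t_0+h)/\mu_O(\psi)$. The function $u_t+t_0+h-a'\psi$ is close to $g$ and has integral zero for $\mu_O$, so its integral is positive for every other invariant measure. Thus $u_t+t_0\in\Lock_\psi$. The law of $\Phi_t+t_0$ proves prevalence for finite $r\ge2$. The law from Part I) also serves for $r=1$.

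\emph{The case $r=\infty$.} Let $r\ge3$. Any positive multiple of $\Phi_t+t_0$ works equally well. The set $B_r=\{u:\|u\|_{C^3}\le r\}$ has compact closure in $C^2$, and $\Lock_\psi$ is open. By Fatou's lemma, scaling and truncating the series gives a random smooth function $\Psi_r$, with finite-dimensional compact range, such that
\[\|\Psi_r\|_{C^r}\le2^{-r},\qquad \mathbb P(u+\Psi_r\in\Lock_\psi)\ge1-1/r\quad\text{for all }u\in B_r.\]
Take the $\Psi_r$ independent. The law of $\Psi=\sum_{r\ge3}\Psi_r$ has compact support in $C^\infty$. For smooth $u$, conditioning on all terms but the $r$-th gives $\mathbb P(u+\Psi\in\Lock_\psi)\ge1-1/r$ for all large $r$.
\end{proof}

It remains to prove Proposition \ref{P:Per}.

\subsection{The support of a typical minimizing measure}\label{S:Support}

Put $\df(\nu)=\nu(u_t)-\beta(u_t)$ for invariant $\nu$, and $\|\nu\|=\sup_k|\nu(\varphi_k)|$ for signed measures $\nu$.

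\begin{lem}\label{L:Prob}
Almost every $t$ has the following properties.
\begin{itemize}
\item[(a)] $|\nu(\varphi_k)-\mu(\varphi_k)|\le C_tk^2\df(\nu)^{1/3}$ for all $k$, all minimizing $\mu$ and all invariant $\nu$. In particular the minimizing measure is unique.
\item[(b)] Let $K$ be a compact invariant set of zero topological entropy, and let $\ve>0$. There is a neighbourhood $U$ of $K$ such that, for large $N$, all periodic orbits $O,O'\subset U$ of period at most $N$ satisfy
\[\|\mu_O-\mu_{O'}\|\le e^{\ve N}\bigl(\df(\mu_O)+\df(\mu_{O'})\bigr).\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\Delta_{k,h}=2\beta(u_t)-\beta(u_t+h\varphi_k)-\beta(u_t-h\varphi_k)$, which is nonnegative by concavity. As a function of $t_k$ alone, $\beta(u_t)$ is a $C$-Lipschitz function $b$, and
\[\int_0^1\Delta_{k,h}\,dt_k=\Bigl(\int_0^h-\int_1^{1+h}\Bigr)\bigl(b(s)-b(s-h)\bigr)\,ds\le Ch^2.\]
So the sum of $k^{-2}h^{-3/2}\Delta_{k,h}$ over all $k$ and all dyadic $h\le1$ has finite expectation. Almost surely, $\Delta_{k,h}\le C_tk^2h^{3/2}$ for all of them. Bound $\beta(u_t\pm h\varphi_k)$ from above using $\nu$ for one sign and $\mu$ for the other. This gives
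\[h|\nu(\varphi_k)-\mu(\varphi_k)|\le\df(\nu)+\Delta_{k,h}.\]
Take $h$ comparable to $\df(\nu)^{2/3}$, or let $h\to0$ if $\df(\nu)=0$. Uniqueness follows because the probes separate measures.

(b) Fix a countable base of $X$ closed under finite unions. For $U$ in it, let $P_U(N)$ be the number of periodic orbits in $U$ of period at most $N$. For a fixed $\nu=\mu_O-\mu_{O'}$, varying one coordinate shows that $\mathbb P(|\nu(u_t)|<a\|\nu\|)\le2a$. By the Borel--Cantelli lemma, almost surely, for each $U$ and all large $N$,
\[\|\mu_O-\mu_{O'}\|\le N^2P_U(N)^2|\mu_O(u_t)-\mu_{O'}(u_t)|\]
for all these orbits. Given $K$, cover it by at most $e^{\ve m/3}$ open Bowen balls of some length $m$ and radius $\ve_0/2$. Choose $U\supset K$ in the base and inside their union. By {\bf ASP}(1), a periodic point with orbit in $U$ is determined by its period and the balls visited at times $0,m,2m,\dots$ within one period. Hence $P_U(N)\le Ne^{\ve(N+m)/3}$.
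\end{proof}

Fix such a $t$. Let $\mu$ be the minimizing measure, which is ergodic, and let $K=\operatorname{supp}\mu$. Note that $TK=K$. \emph{From now on we assume that $K$ is infinite, and seek a contradiction.}

By Lemma \ref{L:Cycle}, a periodic orbit that shadows a $\delta$-cycle $\gamma$ in $K$ has $\df\le C\delta$. Therefore
\begin{equation}\label{E:weak}
|\mu_\gamma(\varphi_k)-\mu(\varphi_k)|\le Ck^2\delta^{1/3}.
\end{equation}

\begin{lem}\label{L:Ent}
$K$ is uniquely ergodic and has zero topological entropy.
\end{lem}

\begin{proof}
Closing up almost recurrent segments of a generic orbit and using \eqref{E:weak}, we see that every ergodic measure on $K$ equals $\mu$. It remains to show that $h(\mu)=0$.

We use the lemma of Bressaud and Quas in the form \cite[Lemma 3.3]{HLMXZ}, which needs only {\bf ASP} and the Lipschitz property. It says that for each $k$ and all large $n$ there is a periodic orbit $O$, of period at most $n$, contained in the $n^{-k}$-neighbourhood of $K$. By Lemma \ref{L:Cycle}, $\df(\mu_O)\le Cn^{-k}$.

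Fix $\kappa>0$ and take $2^m$ comparable to $n^\kappa$. Let $\theta$ be the sum of the functions $\chi(2^mx-z)$ whose support misses $O$. Lemma \ref{L:Prob}(a) gives $\mu(\theta)\le Cm^22^{(r+3D)m}n^{-k/3}$, which tends to zero if $k$ is large. So $n$ balls of radius $Cn^{-\kappa}$ carry at least half of $\mu$. Their diameters in the Bowen metric of length $\kappa\log n/(2\log\Lambda)$ tend to zero. Katok's formula \cite{Ka} expresses $h(\mu)$ as the lower growth rate of the number of small Bowen balls needed to cover half of $\mu$. Hence $h(\mu)\le2\log\Lambda/\kappa$, and $\kappa$ is arbitrary.
\end{proof}

Lemma \ref{L:Prob}(b) now applies to $K$. For $\delta$-cycles $\gamma,\gamma'$ in $K$ of length at most $N$, it gives
\begin{equation}\label{E:strong}
\|\mu_\gamma-\mu_{\gamma'}\|\le e^{o(N)}\delta\qquad(N\to\infty,\ \delta\to0).
\end{equation}

Zero entropy, {\bf ASP}(1) and $TK=K$ imply that $K$ is covered by $\eta^{-o(1)}$ sets of diameter $\eta$. An \emph{$\eta$-component} is a class of the equivalence relation on $K$ generated by $d(x,y)\le\eta$. Its diameter is at most $2\eta$ times this covering number, so $K$ is totally disconnected. A union of $\eta$-components is called \emph{$\eta$-isolated}.

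Let $E\subset K$ be $\eta$-isolated, and let $E^+$ be its $\eta/4$-neighbourhood. On the $\eta/4$-neighbourhood of $K$, the function $\pi_l1_{E^+}$ is $m^22^{rm}$ times a sum of $\eta^{-o(1)}$ probes of a level $m$ with $2^{-m}$ comparable to $\eta$. Thus every signed measure $\nu$ carried by that neighbourhood satisfies
\begin{equation}\label{E:test}
|\nu(\pi_l1_{E^+})|\le\eta^{-r-o(1)}\max_{k\le C\eta^{-D}}|\nu(\varphi_k)|.
\end{equation}

Fix a partition of $K$ into clopen sets of small diameter. An \emph{orbit} means a bi-infinite orbit $\omega=(\omega_\tau)_{\tau\in\Z}$ in $K$. It is determined by its itinerary, and we say that two orbits \emph{agree} on a time interval if their itineraries do. We have
\begin{align}
d(\omega_0,\omega_0')\le c\Lambda^{-j}&\ \Longrightarrow\ \omega,\omega'\text{ agree on }[0,j],\label{E:code1}\\
\omega,\omega'\text{ agree on }[-j,j]&\ \Longrightarrow\ d(\omega_0,\omega_0')\le Ce^{-\lambda j}.\label{E:code2}
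\end{align}
\emph{Words} are finite blocks of itineraries, and $[w]\subset K$ is the cylinder of a word $w$. Let $p(n)$ be the number of words of length $n$, with real arguments rounded up. Then $n<p(n)=e^{o(n)}$. The \emph{Rauzy graph} $G_n$ has the $n$-words as vertices and the $(n+1)$-words as edges. It is strongly connected. The measure $\mu$ gives a positive flow on its edges, and this flow is a convex combination of normalized simple cycles.

\begin{prop}\label{P:Rigid}
There is an integer $\rho\ge2$ such that the following hold.
\begin{itemize}
\item[(a)] For large $n$, every closed path in $G_{\rho n}$ contains each $n$-word $w$ with frequency exactly $\mu[w]$. Moreover $\mu[w]\ge1/p(\rho n)$.
\item[(b)] For large $k$ there is an integer $N>k/\rho$ with this property: if several paths in $G_k$ are at the same vertex at the same time, then all the times at which a given $k$-word occurs in any of them are congruent modulo $N$. Each $k$-word has measure at most $\rho/k$.
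\item[(c)] $\liminf_n p(n)/n<\infty$.
\end{itemize}
\end{prop}

\begin{proof}
(a) By \eqref{E:code2}, a simple cycle in $G_{\rho n}$ gives a $Ce^{-\lambda\rho n/2}$-cycle in $K$ whose points lie in the corresponding $n$-cylinders. These cylinders are $c\Lambda^{-n}$-isolated. By \eqref{E:weak} and \eqref{E:test}, the frequency of $w$ differs from $\mu[w]$ by at most
\[C\Lambda^{(r+2D+1)n}e^{-\lambda\rho n/6}\le e^{-n},\]
if $\rho$ is large. These frequencies are rationals with denominators at most $p(\rho n)=e^{o(n)}$. So they are the same for all simple cycles, hence for all closed paths, and they equal $\mu[w]$.

Let $N(n)$ be the greatest common divisor of the lengths of closed paths in $G_{\rho n}$. Then $N(n)\mu[w]$ is a positive integer, so
\begin{equation}\label{E:N}
\mu[w]\ge1/N(n),\qquad p(n)\le N(n)\le p(\rho n).
\end{equation}

(b) The vertices of $G_{\rho n}$ have a \emph{phase} in $\Z/N(n)$ that increases by one along edges, and each phase has measure $1/N(n)$. Take $n=\lfloor k/\rho\rfloor$ and $N=N(n)$.

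(c) We claim that a word of length $p(n)>\rho^2n$ is determined by its prefix and suffix of length $\rho^2n$. Two such words are paths of equal length in $G_{\rho^2n}$ with the same ends. Close them with the same return path. By (a) they contain the same $\rho n$-words with the same multiplicities. As $p(n)\le N(n)$, the position of each of these words is determined by its phase. This proves the claim.

The prefix determines the phase of the suffix. By \eqref{E:N}, at most $N(\rho^2n)/N(n)\le p(\rho^3n)/p(n)$ words of length $\rho^2n$ have a given phase. With $R=\rho^3$ we obtain
\[p(p(n))\,p(n)\le p(Rn)^2.\]
Suppose that $p(n)\ge R^3n$ for all large $n$. Then $p(R^3n)p(n)\le p(Rn)^2$. The nonnegative numbers $d_j=\log p(R^{j+1})-\log p(R^j)$ thus eventually satisfy $d_{j+1}+d_{j+2}\le d_j$, so they are summable. This makes $p$ bounded, a contradiction.
\end{proof}

\subsection{Proof of Part I) of Theorem \ref{T:Main}}\label{S:PartI}

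Let $Y$ be either $K$ or the one-sided subshift $\Sigma^+$ of itineraries. On $\Sigma^+$ we use the metric $e^{-j}$, where $j$ is the first time of disagreement, and we still denote the map, the metric and the measure by $T,d,\mu$. In both cases $Y$ lies in a system with {\bf ASP}, and \eqref{E:code1} and \eqref{E:code2} hold. Components and isolated sets now refer to $Y$.

\begin{prop}\label{P:Two}
For every $H\ge1$ there are a constant $C$ and arbitrarily small $\delta$ such that:
\begin{itemize}
\item $p(H\log\frac1\delta)\le C\log\frac1\delta$;
\item there are two $\delta^{11/5}$-cycles in $Y$, of length at most $C\log\frac1\delta$, whose empirical measures differ on some $\delta$-component.
\end{itemize}
\end{prop}

Assume this, and take $Y=K$ and $r=2$. The two measures differ on a $\delta$-component by at least $(C\log\frac1\delta)^{-2}$. By \eqref{E:strong} and \eqref{E:test} they differ by at most $\delta^{11/5-2-o(1)}$. This contradiction proves Proposition \ref{P:Per} in case I).

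\subsubsection{Proof of Proposition \ref{P:Two}}

By Proposition \ref{P:Rigid}(c) and \eqref{E:code2}, there are $C_0$ and arbitrarily large $n$ such that $p(Hn)\le C_0n$ and $Y$ is covered by $C_0n$ sets of diameter at most $e^{-n}$. For $\delta\ge e^{-n}$, let $\Gamma(\delta)$ be the graph whose vertices are the $\delta$-components, with an edge $B\to B'$ when $TB\cap B'\ne\emptyset$. It is strongly connected and carries the positive flow $\mu(B\cap T^{-1}B')$. It has at most $C_0n$ vertices, each of diameter at most $2C_0n\delta$. A closed path in it gives a $2C_0n\delta$-cycle.

Let $\sigma=2.28$, so that $\sigma>9/4$ and $\sigma^3<12$. Fix a large $J$, and put
\[\delta_j=\exp(-\sigma^{j-J-1}n),\qquad\Gamma_j=\Gamma(\delta_j),\qquad0\le j\le J+1.\]
It suffices to find $j\le J$ and two simple cycles in $\Gamma(\delta_j^{9/4})$ that visit some $\delta_j$-component with different frequencies. Suppose there are none.

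Then every closed path in $\Gamma(\delta_j^{9/4})$, and hence in $\Gamma_{j+1}$, visits each $\delta_j$-component $B$ with frequency $\mu(B)$. Let $N_j$ be the least common denominator of these measures. It divides the length of each such path. So there is a phase $\vartheta_j:Y\to\Z/N_j$, constant on $\delta_j^{9/4}$-components, with $\vartheta_j\circ T=\vartheta_j+1$. Each phase has measure $1/N_j$. It follows that $N_j\le C_0n$ and that $N_j$ divides $N_{j+1}$. By ergodicity, $\vartheta_{j+1}-\vartheta_j$ is constant modulo $N_j$.

By \eqref{E:code1}, each $\delta_0$-component lies in a cylinder of length $c\sigma^{-J-1}n$, with $c$ independent of $J$. Hence $N_0\ge c\sigma^{-J-1}n$. We shall prove that
\begin{equation}\label{E:twelve}
N_{j+3}\ge12N_j\qquad(0\le j\le J-3).
\end{equation}
Since $\sigma^3<12$, this contradicts $N_J\le C_0n$ when $J$ is large.

No $\Gamma_j$ is a single cycle, since otherwise {\bf ASP}(1) would make $Y$ finite. If $N_{j+1}=N_j$, then $\Gamma_{j+1}$ has one vertex in each phase and is a single cycle. So $N_{j+1}\ge2N_j$. Call $j$ \emph{tight} if equality holds. To prove \eqref{E:twelve} we must exclude three consecutive tight indices.

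Let $j$ be tight. Each phase $\vartheta_j$ then contains either one vertex of $\Gamma_{j+1}$ or two of equal measure. Between consecutive phases with two vertices each, the flow is proportional to a doubly stochastic matrix. So the edges there form either a perfect matching or a complete bipartite graph. A \emph{corridor} is a maximal interval of phases with two vertices each, joined by perfect matchings. It has two \emph{tracks}, and it has ends because $\Gamma_{j+1}$ is not a single cycle. Between all other consecutive phases, every possible edge is present. Thus a path is given by a free choice of track at each passage through a corridor.

Call a corridor \emph{essential} if its tracks project to different paths in $\Gamma_j$. There is at least one, since otherwise all orbits would follow one periodic path in $\Gamma_j$.

\emph{If $j-1$ and $j$ are tight, then $\Gamma_{j+1}$ has exactly one essential corridor.} Indeed, changing one track in a closed path of length $N_j$ does not change its frequencies in $\Gamma_j$. If the two tracks project to different vertices at phase $i$, this must be compensated at the only other phase with the same value of $\vartheta_{j-1}$, which is $i+N_j/2$. So an essential corridor contains more than half of the phases.

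Now let $j-2,j-1,j$ be tight. Take closed paths $\gamma,\gamma'$ of length $N_j$ in $\Gamma_{j+1}$ that differ only in the essential corridor. Their projections to $\Gamma_j$ have length $2N_{j-1}$ and the correct frequencies. Each therefore uses the two tracks of the unique essential corridor of $\Gamma_j$ alternately. Hence their projections to $\Gamma_{j-1}$ coincide after a shift $\tau\in\{0,N_{j-1}\}$. By {\bf ASP}, the associated $2C_0n\delta_{j+1}$-cycles are, after this shift, shadowed by the same periodic orbit. So the vertices $\gamma(i)$ and $\gamma'(i+\tau)$ are within $Cn\delta_{j+1}<\delta_j^{9/4}$ of each other for all $i$. They have the same phase $\vartheta_j$, which gives $\tau=0$. They also lie in the same $\delta_j$-component, so the corridor is not essential. This contradiction proves \eqref{E:twelve}.\qed

\subsection{Proof of Part II) of Theorem \ref{T:Main}}\label{S:PartII}

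Suppose that $Y=\Sigma^+$, or that $Y=K$ and $T$ is expanding. Then
\begin{equation}\label{E:exp}
\omega,\omega'\text{ agree on }[0,j]\ \Longrightarrow\ d(\omega_0,\omega'_0)\le Ce^{-\lambda j}d(\omega_j,\omega'_j).
\end{equation}
The next proposition gives a \emph{polygon}: $q$ pasts and $q$ futures, matched in two different ways by orbits of $Y$.

\begin{prop}\label{P:Poly}
For every large $H$ there are $b\in(0,1/2)$, $q\ge2$, and a sequence $n\to\infty$ with $p(Hn)\le Cn$, for which there exist orbits $\omega^i,\tom^i$ $(i\in\Z/q)$ with these properties.
\begin{itemize}
\item[P1)] All $2q$ orbits agree on $[0,bn]$, and at time $0$ they are within $e^{-n+o(n)}$ of each other.
\item[P2)] $\tom^i$ and $\omega^{i+1}$ agree on $[-bn,0]$. For $i\ne j$, the orbits $\omega^i,\omega^j$ disagree at some time in $[-o(n),0)$.
\item[P3)] $d(\omega^i_0,\tom^i_0)\le e^{-(1+b)n}$, and $d(\omega^i_0,\omega^j_0)\ge e^{-n-o(n)}$ for $i\ne j$.
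\end{itemize}
\end{prop}

\subsubsection{Proof of Proposition \ref{P:Poly}}

\emph{The critical scale.} Let $\zeta$ be the difference of the two empirical measures in Proposition \ref{P:Two}. By \eqref{E:code1}, both cycles follow closed paths in $G_k$ with $k=\lfloor c\log\frac1\delta\rfloor$. So $\zeta$ vanishes on cylinders of length $\lfloor k/\rho\rfloor$. By \eqref{E:exp} it vanishes on all $\delta^{c}$-components, for a smaller $c$.

Let $n$ be the largest integer such that $\zeta$ vanishes on all $e^{-n}$-components. Then $c\log\frac1\delta\le n<\log\frac1\delta$, so $p(Hn)\le Cn$ and both cycles are $e^{-2n}$-cycles. There is an $e^{-n-1}$-component $B$ with $\zeta(B)\ne0$. Its diameter is at most $Cne^{-n}$. Fix an orbit $\omega^*$ with $\omega^*_0\in B$.

\emph{Two gaps.} Fix $\kappa>0$ with $8\kappa\log\Lambda<1$, and let $I=[\kappa n,2\kappa n]$. Let $\Omega$ be the set of orbits that agree with $\omega^*$ on $I$. By Proposition \ref{P:Rigid}, the word of $\omega^*$ on $I$ has measure at most $C/n$, while each word of length at most $Hn/\rho-1$ has measure at least $1/(Cn)$. So the orbits in $\Omega$ have boundedly many itineraries on $[-Hn/3\rho,Hn/3\rho]$. As $H$ is large, this itinerary determines the points at times in $[-n,n]$ up to $e^{-3n}$.

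Choose one orbit for each of these itineraries. Pass to a subsequence along which their number is constant and, for each pair, the last time of disagreement before $I$, divided by $n$, converges in $[-\infty,\kappa]$. The times with limit zero lie in $[-k,k)$ for some $k=o(n)$. Move the origin of time to $k$, keeping $I$ in place, so that $\omega^*_{-k}\in B$. Pass to a further subsequence along which $n^{-1}\log d(\omega_0,\omega_0')$ converges for each chosen pair. We obtain $a\in(0,\kappa/2)$ such that, for all $\omega,\omega'\in\Omega$:
\begin{itemize}
\item[G1)] their last disagreement before $I$, if there is one, is either in $[-2k,0)$ or outside $[-an,an]$;
\item[G2)] $d(\omega_0,\omega_0')$ is either $e^{-n+o(n)}$ or outside $[e^{-(1+a)n},e^{-(1-a)n}]$.
\end{itemize}
By \eqref{E:code1}, an orbit within $e^{-n/2}$ of $\omega^*$ at a time in $[-an,an]$ agrees with $\omega^*$ from that time to the end of $I$.

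\emph{A matrix with zero margins.} Let $V$ be the ball in $Y$ of radius $e^{-(1-a/2)n}$ about $\omega^*_0$. By G2), $V$ splits into classes $E_1,E_2,\dots$ of diameter less than $e^{-(1+a)n}$, at mutual distances $e^{-n+o(n)}$. Put $m=\lfloor an/(4\log\Lambda)\rfloor$. For an $m$-word $\alpha$ define
\[\zeta(\alpha,j)=\zeta([\alpha]\cap T^{-m}E_j).\]
The cycles have jumps at most $e^{-2n}$. Hence $\zeta(T^{-i}E)=\zeta(E)$ whenever $0\le i\le2m$ and $E$ is $e^{-n-1}$-isolated.

All points of $V$ are within $e^{-n+o(n)}$ of $\omega^*_0$. So $[\alpha]\cap T^{-m}V$ is $e^{-n}$-isolated, and $\sum_j\zeta(\alpha,j)=0$.

Next let $x\in E_j$, and let $\omega$ be an orbit with $d(\omega_m,T^mx)\le e^{-n}$. Then $\omega$ agrees with $\omega^*$ from time $m$ to the end of $I$. By G1) it does so from time $0$. By \eqref{E:exp}, $d(\omega_0,x)\le Ce^{-\lambda m-n}$, so $\omega_0\in E_j$. This shows that $F=T^mE_j$ is $e^{-n}$-isolated and that $T^{-m}F=E_j$. Therefore
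\[\sum_\alpha\zeta(\alpha,j)=\zeta(T^{-2m}F)=\zeta(F)=0.\]

Finally, $T^kB\subset V$. By \eqref{E:exp}, the set $T^{-(m-k)}B$ is a union of sets $[\alpha]\cap T^{-m}E_j$. Its $\zeta$-measure is $\zeta(B)\ne0$, so the matrix $\zeta(\alpha,j)$ is not zero.

Its nonzero entries form a bipartite graph of bounded size with no vertex of degree one. Take a simple cycle in it, and label the vertices $\alpha_1,E_1,\dots,\alpha_q,E_q$, where $q\ge2$. Choose orbits with
\[\omega^i_{-m}\in[\alpha_i]\cap T^{-m}E_i,\qquad\tom^i_{-m}\in[\alpha_{i+1}]\cap T^{-m}E_i.\]
Along a subsequence $q$ is constant. Properties P1)--P3) follow from G1) and G2), with $b=a/(8\log\Lambda)$.\qed

\subsubsection{Proof of Proposition \ref{P:Per} for expanding maps}

Apply Proposition \ref{P:Poly} with $Y=K$. Put $m=\lfloor bn\rfloor$ and $\delta=e^{-(1+\lambda b/2)n}$. By P1), P2) and \eqref{E:exp},
\begin{equation}\label{E:dip}
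d(\omega^{i+1}_\tau,\tom^i_\tau)\le e^{\lambda\tau-n+o(n)}\qquad(-m\le\tau\le0).
\end{equation}
Thus the segment of $\tom^i$ over $[-m,0]$ starts within $\delta$ of that of $\omega^{i+1}$, and by P3) it ends within $\delta$ of that of $\omega^i$.

Since $p(Hn)\le Cn$, a path in a Rauzy graph joins any two points of $K$ by a $\delta$-pseudo-orbit of length at most $Cn$. Fix a base point. Choose such pseudo-orbits $P_i$ from it to $\omega^i_{-m}$, and $P'_i$ from $\omega^i_0$ back to it. Form one cycle by concatenating over $i$ the pieces $P_i$, the segment of $\omega^i$, and $P_i'$. Form another from $P_{i+1}$, the segment of $\tom^i$, and $P'_i$. These are $2\delta$-cycles of the same length $O(n)$. Their counting measures differ by
\[\nu=\sum_i\sum_{\tau=-m}^{-1}\bigl(\delta_{\omega^{i+1}_\tau}-\delta_{\tom^i_\tau}\bigr).\]
By \eqref{E:strong}, $\|\nu\|\le e^{o(n)}\delta$.

For a small $\kappa>0$ let $k_1=\lfloor\kappa n\rfloor$ and $k_0=\lfloor\lambda\kappa n/(2\rho\log\Lambda)\rfloor$. Let $W$ be the word of $\omega^1$ on $[-k_0,k_1)$. Its cylinder is $c\Lambda^{-k_0-k_1}$-isolated, so \eqref{E:test} gives
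\begin{equation}\label{E:upper}
|\nu(\pi_l1_{[W]})|\le\Lambda^{2r\kappa n}e^{-(1+\lambda b/2)n+o(n)}.
\end{equation}

During $[-m,0)$, the orbits $\omega^{i+1}$ and $\tom^i$ visit $[W]$ at the same times. By P1) and Proposition \ref{P:Rigid}(b), all such times are congruent to $-k_0$ modulo some $N>k_1/\rho\ge k_0$. So either $\tau=-k_0$ or $\tau<-k_1/\rho$. By \eqref{E:dip}, the times $\tau<-k_1/\rho$ contribute at most $e^{-\lambda\kappa n/\rho-n+o(n)}$ to $\nu(\pi_l1_{[W]})$.

At $\tau=-k_0$ only the pair $\omega^1,\tom^0$ contributes, by P2). By P3), the distance between its two points is at least
\[\Lambda^{-k_0}e^{-n-o(n)}\ge e^{-\lambda\kappa n/(2\rho)-n-o(n)}.\]
This term dominates the others. For some coordinate $\pi_l$ it is thus a lower bound for $|\nu(\pi_l1_{[W]})|$, up to a constant factor. For small $\kappa$ this contradicts \eqref{E:upper}.\qed

\subsection{Proof of Part III) of Theorem \ref{T:Main}}\label{S:PartIII}

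Since $K$ is infinite, both $E^u$ and $E^s$ are nontrivial on $K$. Put
\[\lambda_u=\mu(\log\|Df|E^u\|),\qquad\lambda_s=-\mu(\log\|Df|E^s\|).\]
Replacing $f$ by $f^{-1}$ if necessary, we assume that $\lambda_u\le\lambda_s$.

Extend the partition of $K$ to disjoint open sets of small diameter $\ve_1$. Fix a large $m_0$, and let $\Sigma_0$ be the set of bi-infinite sequences whose blocks of length $m_0$ are words. By the shadowing lemma, each $a\in\Sigma_0$ is the itinerary of exactly one orbit $(x_\tau(a))$ in $X$. The estimate \eqref{E:code2} holds for these orbits too.

Let $a,a'\in\Sigma_0$ spell the same word on $[0,\ell)$, and let $0\le\tau\le\ell$. Then
\begin{equation}\label{E:dist}
d(x_\tau(a),x_\tau(a'))\le
\begin{cases}e^{-\lambda_u(\ell-\tau)+o(\ell)}&\text{if they agree on }(-\infty,\ell),\\
e^{-\lambda_s\tau+o(\ell)}&\text{if they agree on }[0,\infty).\end{cases}
\end{equation}
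The first bound is an equality, up to $e^{o(\ell)}$, if $a_\ell\ne a'_\ell$. Indeed, in the first case the two points lie on one local unstable manifold. By conformality, each iterate multiplies their Riemannian distance by $\|Df|E^u\|$, up to a factor that tends to one with the distance. The Birkhoff averages of $\log\|Df|E^u\|$ converge uniformly on $K$, by Lemma \ref{L:Ent}. The second case is symmetric.

\begin{lem}\label{L:Quad}
Let $a^{ij}\in\Sigma_0$, $i,j\in\{0,1\}$, spell the same word on $[0,\ell)$. Suppose that the part before time $0$ depends only on $i$, and the part from time $\ell$ on depends only on $j$. Put $Q_\tau(g)=\sum_{i,j}(-1)^{i+j}g(x_\tau(a^{ij}))$. Then
\[\sum_{\tau\in\Z}|Q_\tau(g)|\le\|g\|_{C^2}\,e^{-\lambda_u\ell+o(\ell)}.\]
\end{lem}

\begin{proof}
Write $A$ for a quantity of the form $e^{-\lambda_u\ell+o(\ell)}$. By \eqref{E:dist}, the unstable sides of the quadrilateral are at most $A$ at time $0$, and they decay exponentially backward. The stable sides are at most $A$ at time $\ell$, and they decay forward. This deals with $\tau<0$ and $\tau\ge\ell$.

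For $0\le\tau<\ell$, the product of a stable and an unstable side is at most $A$, because $\lambda_u\le\lambda_s$. Let $\xi_\tau=\sum(-1)^{i+j}x_\tau(a^{ij})\in\R^D$. Extend functions off $M$ by the nearest point projection. Taylor's formula gives
\[Q_\tau(g)=Dg(x_\tau(a^{00}))\,\xi_\tau+O\bigl(\|g\|_{C^2}(A+\ve_1|\xi_\tau|)\bigr).\]
Applied to the extension $F$ of $f$, it gives
\[\xi_{\tau+1}=DF(x_\tau(a^{00}))\,\xi_\tau+O(A+\ve_1|\xi_\tau|).\]
The cocycle $DF$ over $X$ is hyperbolic: it expands $E^u$, contracts $E^s$ and kills the normal bundle. Solving forward in the contracted directions and backward in $E^u$, we find
\[\max_{0\le\tau\le\ell}|\xi_\tau|\le C\bigl(|\xi_0|+|\xi_\ell|+A+\ve_1\max_{0\le\tau\le\ell}|\xi_\tau|\bigr).\]
Here $|\xi_0|,|\xi_\ell|\le2A$, and $C$ does not depend on $\ve_1$. For small $\ve_1$ the last term is absorbed, and the lemma follows.
\end{proof}

\begin{lem}\label{L:Def}
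Suppose $p(\rho(\ell+1))\le C\ell$. The periodic orbit coded by any closed path in $G_\ell$ has $\df\le e^{-\lambda_u\ell+o(\ell)}$.
\end{lem}

\begin{proof}
We use Sinai's reduction to one-sided functions \cite{Si}. Let $g=u_t-\beta(u_t)$, and let $S$ be the shift. Choose a left extension in $\Sigma_0$ for each $m_0$-word. For $a\in\Sigma_0$, let $a^\flat$ be obtained by replacing the past of $a$ by the extension chosen for its word on $[0,m_0)$. The function
\[g^+(a)=g(x_0(a^\flat))+\sum_{\tau\ge0}\bigl(g(x_\tau(S(a^\flat)))-g(x_\tau((Sa)^\flat))\bigr)\]
equals $g\circ x_0+h\circ S-h$, where $h(a)=\sum_{\tau\ge0}(g(x_\tau(a))-g(x_\tau(a^\flat)))$. Suppose that $a,a'$ begin with the same $(\ell+1)$-word. Then $|g^+(a)-g^+(a')|\le A=e^{-\lambda_u\ell+o(\ell)}$, by \eqref{E:dist} and by Lemma \ref{L:Quad} applied to $S(a^\flat)$, $S(a'^\flat)$, $(Sa)^\flat$, $(Sa')^\flat$.

Give each edge of $G_\ell$ the value of $g^+$ at some sequence beginning with it. Every closed path has mean weight at least $-A$, and the flow of $\mu$ has mean weight at most $A$. By Proposition \ref{P:Rigid}(a), that flow is at least $1/(C\ell)$ on each edge. Subtracting from it $1/(C\ell)$ times the normalized flow of the given path leaves a nonnegative combination of closed paths. So the given path has mean weight at most $2C\ell A$.
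\end{proof}

\subsubsection{Proof of Proposition \ref{P:Per} for conformal hyperbolic sets}

Put $R=4+4\lambda_u/\lambda$. Apply Proposition \ref{P:Poly} with $Y=\Sigma^+$ and a large $H>2\rho R$, and identify orbits with their itineraries. All the orbits agree on $[0,n')$ for some $n'=n-o(n)$. The orbits $\omega^i,\tom^i$ agree on $[0,(1+b)n)$. For $i\ne j$, the first nonnegative time at which $\omega^i,\omega^j$ disagree is $n+o(n)$.

Let $y^i$ be the sequence equal to $\omega^{i+1}$ at negative times and to $\omega^i$ at nonnegative times. Let $\ell=\lfloor(1+b/2)n\rfloor$. Each block of $y^i$ of length $\ell+1$ is a block of $\omega^i$, of $\tom^i$ or of $\omega^{i+1}$, according as it starts in $[0,\infty)$, in $[-bn,0)$ or earlier. So $y^i$ is a path in $G_\ell$.

Fix a word $v$ of length $\lceil Rn\rceil$. By Proposition \ref{P:Rigid}(a), every word of length $Cn$ contains $v$, if $C$ is large. In $\omega^i$ choose an occurrence of $v$ inside $[-Cn,0)$ and one inside $(2n,Cn]$. Let $s_i$ and $s_i'$ be their centres. Repeat periodically the block of $\omega^i$ on $[s_i,s_i')$, and also the block of $y^i$ on $[s_{i+1},s_i')$. This gives $2q$ closed paths in $G_\ell$.

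Let $\nu$ be the sum of the counting measures, over these periods, of the first $q$ periodic orbits, minus the same sum for the last $q$. It has total mass zero. Lemmas \ref{L:Prob}(b) and \ref{L:Def} give
\[\|\nu\|\le e^{-\lambda_u(1+b/2)n+o(n)}.\]

For a small $\kappa>0$ let $k_1=\lfloor\kappa n\rfloor$, $k_0=\lfloor k_1/\rho\rfloor$ and $k=k_0+k_1$. Let $W$ be the word of $\omega^1$ on $[-k_0,k_1]$. Let $E\subset K$ be the set of points with itinerary $W$ on $[-k,0]$. It is $c\Lambda^{-k}$-isolated. All the orbits considered lie within $Ce^{-\lambda\ell/2}$ of $K$. So, for small $\kappa$, such an orbit is in $E^+$ exactly at the times when an occurrence of $W$ ends. For $\phi=\pi_l1_{E^+}$, \eqref{E:test} gives
\begin{equation}\label{E:upper2}
|\nu(\phi)|\le\Lambda^{2r\kappa n}e^{-\lambda_u(1+b/2)n+o(n)}.
\end{equation}
On the other hand, by \eqref{E:code2} and the choice of $R$,
\[\nu(\phi)=\sum_i\Bigl(\sum_{s_i\le\tau<s_i'}\phi(x_\tau(\omega^i))-\sum_{s_{i+1}\le\tau<s'_i}\phi(x_\tau(y^i))\Bigr)+O(e^{-\lambda_un}).\]
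By Proposition \ref{P:Rigid}(b), only times $\tau\equiv k_1$ modulo some $N>k_1/\rho$ contribute. We consider four ranges.

\emph{Times $\tau<k_1$.} Pair $\omega^{i+1}$ with $y^i$. They agree on $(-\infty,n')$, and $\tau\le k_1-N$. By \eqref{E:dist} the total is at most $e^{-\lambda_u(n-k_1+k_1/\rho)+o(n)}$.

\emph{Time $\tau=k_1$.} By P2), only $\omega^1$ and $y^0$ are in $E^+$. By the equality case of \eqref{E:dist}, their distance is $e^{-\lambda_u(n-k_1)+o(n)}$.

\emph{Times $k_1<\tau<n'$.} Now $\tau\ge k_1+N$, so $[\tau-k,\tau]\subset[0,n')$. Either all the orbits are in $E^+$ or none is. For each $i$, add and subtract the two sequences with the pasts of $\omega^i$ and $\omega^{i+1}$ and the future of $\omega^1$. The added terms cancel on summing over $i$. This writes $\sum_i(\pi_l(x_\tau(\omega^i))-\pi_l(x_\tau(y^i)))$ as a sum of $q$ terms $Q_\tau(\pi_l)$. By Lemma \ref{L:Quad} the total is at most $e^{-\lambda_un+o(n)}$.

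\emph{Times $\tau\ge n'$.} Pair $\omega^i$ with $y^i$. They agree on $[0,\infty)$. By \eqref{E:dist} the total is at most $e^{-\lambda_sn+o(n)}\le e^{-\lambda_un+o(n)}$.

For a suitable coordinate $\pi_l$ the time $\tau=k_1$ dominates, and $|\nu(\phi)|\ge e^{-\lambda_un}$. For small $\kappa$ this contradicts \eqref{E:upper2}. The proofs of Proposition \ref{P:Per} and Theorem \ref{T:Main} are complete.\qed

\section{Discussions on the remaining case}\label{S:Disc}

Propositions \ref{P:Rigid} and \ref{P:Two} hold for every system with {\bf ASP} and every finite $r\ge2$. The restriction in Part I) arises because detecting a $\delta$-component costs a factor $\delta^{-r}$, while Proposition \ref{P:Two} supplies accuracy $\delta^{11/5}$. Parts II) and III) avoid this cost by using a polygon. That argument needs the cost of switching between two orbits to be controlled by a single metric on futures. We have no such control for a general non-conformal hyperbolic set, and the following question remains open.

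\begin{ques}
Does Theorem \ref{T:Main} hold for $3\le r\le\infty$ for every smooth Axiom A diffeomorphism in dimension at least three?
\end{ques}

Our perturbations use bump functions. We therefore obtain nothing in Banach spaces of real analytic functions, which \cite{GSZ} treats for analytic expanding circle maps.

\appendix
\section{A substitute for the Ma\~n\'e--Conze--Guivarc'h--Bousch property}\label{S:App}

\begin{lem}\label{L:Cycle}
Let $(X,T)$ satisfy {\bf ASP}, let $u$ be Lipschitz, and let $\mu$ be a non-periodic ergodic minimizing measure. For small $\delta>0$, every $\delta$-cycle $\gamma$ in $\operatorname{supp}\mu$ satisfies $|\mu_\gamma(u)-\beta(u)|\le C\delta$.
\end{lem}

\begin{proof}
Put $g=u-\beta(u)$. Consider any $\delta$-cycle made of $n$ genuine orbit segments, and shadow it by a periodic orbit. By {\bf ASP}(1), the distances between corresponding points add up to at most $C\delta$ on each segment. The sum of $g$ over a periodic orbit is nonnegative, so its sum over the cycle is at least $-Cn\delta$. For $\gamma=(x_i)_{i\in\Z/n}$ this gives $\sum_ig(x_i)\ge-Cn\delta$.

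For the other bound we use Atkinson's theorem \cite{At}, applied to the natural extension. As $\mu$ is ergodic and $\mu(g)=0$, every set of positive measure contains a point that returns to it at arbitrarily large times with Birkhoff sum of modulus less than $\delta$. Choose in this way $y_i$ and $n_i\ge2$ with $y_i,T^{n_i}y_i\in B(x_i,\delta)$. The segment $Ty_i,\dots,T^{n_i-1}y_i$ leads from near $Tx_i$ to near $x_i$, and the sum of $g$ on it is $-g(x_i)+O(\delta)$. These $n$ segments, taken in decreasing order of $i$, form a $C\delta$-cycle. The first paragraph gives $-\sum_ig(x_i)\ge-Cn\delta$.
\end{proof}

\begin{thebibliography}{HLMXZ}

\bibitem[At]{At} \textsc{Atkinson, G.} Recurrence of co-cycles and random walks. \textit{J. London Math. Soc. (2)} 13 (1976), 486--488.

\bibitem[BZ]{BZ} \textsc{Bochi, J.; Zhang, Y.} Ergodic optimization of prevalent super-continuous functions. \textit{Int. Math. Res. Not. IMRN} 19 (2016), 5988--6017.

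\bibitem[BQ]{BQ} \textsc{Bressaud, X.; Quas, A.} Rate of approximation of minimizing measures. \textit{Nonlinearity} 20 (2007), 845--853.

\bibitem[Ca]{Ca} \textsc{Cassaigne, J.} Complexit\'e et facteurs sp\'eciaux. \textit{Bull. Belg. Math. Soc.} 4 (1997), 67--88.

\bibitem[Co]{Co} \textsc{Contreras, G.} Ground states are generically a periodic orbit. \textit{Invent. Math.} 205 (2016), 383--412.

\bibitem[DLZ]{DLZ} \textsc{Ding, J.; Li, Z.; Zhang, Y.} On the prevalence of the periodicity of maximizing measures. arXiv:2303.00536.

\bibitem[GSZ]{GSZ} \textsc{Gao, R.; Shen, W.; Zhang, R.} Typicality of periodic optimization over an expanding circle map. arXiv:2501.10949.

\bibitem[HKL]{HKL} \textsc{Hao, Z.; Koval, I.; Li, Z.} Prevalence of the periodicity of maximizing measures. arXiv:2611.34744.

\bibitem[HLMXZ]{HLMXZ} \textsc{Huang, W.; Lian, Z.; Ma, X.; Xu, L.; Zhang, Y.} Ergodic optimization theory for a class of typical maps. arXiv preprint, April 2019. Statement numbers refer to this version.

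\bibitem[HO]{HO} \textsc{Hunt, B.R.; Ott, E.} Optimal periodic orbits of chaotic systems. \textit{Phys. Rev. Lett.} 76 (1996), 2254--2257.

\bibitem[HSY]{HSY} \textsc{Hunt, B.R.; Sauer, T.; Yorke, J.A.} Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \textit{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem[Ka]{Ka} \textsc{Katok, A.} Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \textit{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem[KH]{KH} \textsc{Katok, A.; Hasselblatt, B.} \textit{Introduction to the modern theory of dynamical systems.} Cambridge University Press, 1995.

\bibitem[Mo]{Mo} \textsc{Morris, I.D.} Maximizing measures of generic H\"older functions have zero entropy. \textit{Nonlinearity} 21 (2008), 993--1000.

\bibitem[Si]{Si} \textsc{Sinai, Ya.G.} Gibbs measures in ergodic theory. \textit{Russian Math. Surveys} 27 (1972), no. 4, 21--69.

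\bibitem[YH]{YH} \textsc{Yuan, G.; Hunt, B.R.} Optimal orbits of hyperbolic systems. \textit{Nonlinearity} 12 (1999), 1207--1224.

\end{thebibliography}
\end{document}
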